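\documentclass[12pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{theorem}[thm]{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\sH}{{\mathcal H}}
\newcommand{\sN}{{\mathcal N}}
\newcommand{\sV}{{\mathcal V}}
\newcommand{\sW}{{\mathcal W}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\gon}{gon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\eu}{eu}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
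\title[Families of $K3$ surfaces near the Arakelov--Yau bound]
{Families of $K3$ surfaces over curves near the Arakelov--Yau bound
and modularity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Let $C$ be a smooth complex projective curve and $f:X\to C$ a projective
family of $K3$ surfaces with semi-stable singular fibres. We always assume
that the period map is not constant. Write $S\subset C$ for the set of points
where the local monodromy on $H^2$ is infinite, and put
$\chi=\deg\Omega^1_C(\log S)$. The Arakelov--Yau inequality
(\cite{JZ}, \cite{Pe}) reads
\begin{equation}\label{AY}
\deg f_*\omega_{X/C}\le\chi .
\end{equation}

Sun, Tan and Zuo \cite{STZ} proved that if $S\ne\emptyset$ and equality
holds, then the very general fibre has Picard number $19$. Moreover, after an
\'etale cover, $C\setminus S$ is a modular curve and $f$ comes from the square
of a family of elliptic curves. Viehweg and Zuo related Arakelov equalities to
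Shimura curves for abelian varieties \cite{VZ2} and in higher weight
\cite{VZ1}. The equality case has since been studied for general period
domains \cite{BCGT}, over bases of higher dimension \cite{CGT}, and in terms
of Kobayashi geodesics \cite{HLZ}. In another direction, the gap rigidity of
Eyssidieux and Mok \cite{EM} concerns compact submanifolds whose second
fundamental form is small at every point.

For a family of Picard number at most $18$ with $S\neq\emptyset$, the theorem
of \cite{STZ} improves (\ref{AY}) by $1$. To our knowledge, no improvement
growing with the number of singular fibres has been published. In this note we
show that modularity is already forced when $\deg f_*\omega_{X/C}$ is within a
fixed \emph{proportion} of $\chi$. The proportion does not depend on $S$, on
the polarization or on the transcendental lattice, and it depends on $C$ only
through the gonality.

To state the result, we say that $f$ is \emph{of Shimura type} if the lines
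$H^{2,0}$ of the fibres, transported to one fibre, all lie in the
complexification of a real $3$-dimensional subspace of $H^2$. The period map
then factors through a map $C\setminus S\to\Gamma'\backslash\sH$, where $\sH$
is the upper half plane and $\Gamma'$ is an arithmetic Fuchsian group
(Lemma \ref{shimura}). Put
$$t(C,S)=\max\Big\{\frac1{\gon(C)},\ \frac{\#S}{\chi}\Big\}.$$

\begin{theorem}\label{main}
There are absolute constants $c,A>0$ such that every family $f:X\to C$ of
semi-stable $K3$ surfaces with
$$\deg f_*\omega_{X/C}>\big(1-c\,t(C,S)^A\big)\deg\Omega^1_C(\log S)$$
is of Shimura type. If moreover $S\ne\emptyset$, then:

{\bf a)} The very general fibre has Picard number $19$. It has a Shioda--Inose
structure whose abelian surface is isogenous to the square of an elliptic
curve.

{\bf b)} A conjugate of $\Gamma'$ is commensurable with $PSL_2(\Z)$, and the
period map has exactly $\chi-\deg f_*\omega_{X/C}$ critical points on
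$C\setminus S$, counted with multiplicity. If this number is zero, then
$C\setminus S$ is the quotient of $\sH$ by a subgroup of finite index in
$\Gamma'$.
\end{theorem}

We deduce this from a statement about an arbitrary base. Give
$Y=C\setminus S=\Gamma\backslash\sH$ its metric of curvature $-1$, so that
$\area(Y)=2\pi\chi$. Let $Y_R$ be the set of points $x\in Y$ at which there
are two loops of length at most $R$ that do not commute in $\pi_1(Y,x)$. Put
$$\ve(f)=1-\chi^{-1}\deg f_*\omega_{X/C}.$$

\begin{theorem}\label{loops}
There are absolute constants $c,A>0$ such that, if $f$ is not of Shimura type,
then $\ve(f)>0$ and
$$\area(Y_R)\le A\,\ve(f)^c\area(Y)\qquad\text{for }R=c\log(1/\ve(f)).$$
\end{theorem}

\begin{remark}
i) One would like to remove the factor $t(C,S)^A$ from Theorem \ref{main}. We
have not been able to decide whether this is possible. By Theorem \ref{loops},
a sequence of counterexamples would have, for every fixed $R$, a vanishing
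proportion of its area in $Y_R$. We have not computed the constants.

ii) Critical points do occur in b). They arise by pulling back an extremal
family along a cover with little ramification outside $S$.
\end{remark}

\begin{corollary}\label{cor}
There is an absolute constant $c>0$ with the following properties.

{\bf i)} If $f:X\to\P^1$ is a family of semi-stable $K3$ surfaces whose very
general fibre has Picard number $\rho\le18$, then
$$\deg f_*\omega_{X/\P^1}\le(1-c)(\#S-2).$$

{\bf ii)} Let $E_1,E_2$ be non-isotrivial semi-stable elliptic curves over
$\C(\P^1)$ which are not geometrically isogenous. Let $\Delta_1,\Delta_2$ be
their minimal discriminants and $S$ the union of their sets of bad places.
Then
$$\deg\Delta_1+\deg\Delta_2\le12(1-c)(\#S-2).$$
\end{corollary}

\begin{remark}
Szpiro's inequality gives ii) with $c=0$. In i), the standard Euler
characteristic argument saves only a bounded amount. The parabolic cohomology
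of the transcendental local system has dimension $2\#S-2(22-\rho)$, and its
Hodge numbers $h^{3,0}=h^{0,3}$ equal $\deg f_*\omega_{X/\P^1}-1$. This gives
$\deg f_*\omega_{X/\P^1}\le\#S-2-(19-\rho)$.
\end{remark}

As in \cite{STZ}, we split off a piece of rank $3$ from the variation of Hodge
structure (VHS), first over $\R$ and then over a number field. Here the real
splitting is only approximate (Section 1). Integrality makes it exact for the
subgroups generated by short loops (Sections 2 and 3). The main step is to
show that few subgroups can split in this way unless the whole VHS does
(Sections 4 and 5). Short loops are produced in Section 6.

Several ideas are borrowed. Section 2 adapts the height functions of Eskin,
Margulis and Mozes \cite{EMM}. Section 3 is a closing lemma in the manner of
Einsiedler, Margulis and Venkatesh \cite{EMV}. Section 6 uses the test
functions of Korevaar \cite{Ko} and of Grigor'yan, Netrusov and Yau
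\cite{GNY}. Theorem \ref{loops} may be compared with the Benjamini--Schramm
convergence of periodic orbits \cite{MR}. Holomorphy is essential in the main
step, since nearly geodesic surfaces in hyperbolic $3$-manifolds can
concentrate along a totally geodesic one (see \cite{AL}).

All constants implied by $\lesssim$, $\asymp$ and $O(\cdot)$ are absolute
unless we say otherwise. The letters $a$ and $\eta_0$ denote small positive
absolute constants, which we decrease when necessary. $B(x,R)$ is the closed
ball in $\sH$. We regard $\Gamma$-invariant objects on $\sH$ as objects on
$Y$.

\section{Weight-2 VHS and approximate $\R$-splitting}

The primitive cohomology of a fibre is a lattice
$\langle-2n\rangle\oplus U^2\oplus E_8(-1)^2$, and the monodromy acts
trivially on its discriminant group. Since $E_8$ represents every positive
even integer, this lattice embeds in the unimodular lattice
$$(\Lambda,Q)=U^2\oplus E_8(-1)^3$$
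of signature $(2,26)$. The monodromy extends to $\Lambda$ by the identity on
the orthogonal complement.

From now on we use only that we have a VHS on $Y$ with lattice $\Lambda$,
Hodge numbers $(1,26,1)$, non-constant period map, and monodromy
$\varrho:\Gamma\to O(\Lambda)$ which is unipotent and non-trivial at each
cusp. The sheaf $f_*\omega_{X/C}$ is the canonical extension of $L=E^{2,0}$.
We often write $\gamma v$ for $\varrho(\gamma)v$.

Let $K=\Omega^1_Y$. Let $D$ and $\bar D$ be the covariant derivatives of types
$(1,0)$ and $(0,1)$, for the flat connection on $\Lambda_\C$ and the Chern
connections on $L$ and $K$. We normalize the metric on $K$ so that
$|Du|=|\nabla u|$ and $\bar DDu=\Delta u$ for real functions $u$, and we
compute in unitary frames. Let $\omega$ be the tautological section of
$\Lambda_\C\otimes L^{-1}$, so that $Q(\omega,\bar\omega)=1$. The Higgs field
$m=D\omega$ has type $(1,1)$. Put
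$$p=|m|^2=-Q(m,\bar m),\qquad q=Q(m,m).$$
The commutator $\bar DD-D\bar D$ is multiplication by $p$ on $L^{-1}$ and by
$-2$ on $K$. By \cite{Sch} we have $\int_Yp=4\pi\deg f_*\omega_{X/C}$. The
structure equations are
\begin{equation}\label{structure}
\bar D\omega=0,\qquad D\omega=m,\qquad\bar Dm=p\,\omega,\qquad
Dm=\beta-q\,\bar\omega,
\end{equation}
where $\beta$ has type $(1,1)$. For $v\in\Lambda_\R$ put
$\sigma_v=Q(v,\omega)$ and $\psi_v=Q(v,m)$. Then
\begin{equation}\label{ode}
\bar D\sigma_v=0,\quad D\sigma_v=\psi_v,\quad\bar D\psi_v=p\,\sigma_v,\quad
D\psi_v=Q(v,\beta)-q\,\bar\sigma_v ,
\end{equation}
and the Hodge norm is given by
\begin{equation}\label{norm}
|v|^2=4|\sigma_v|^2-Q(v,v).
\end{equation}
In Sections 1--5 we fix a number $0<\ve<1$ with $\ve(f)\le\ve$.

\begin{lemma}\label{basic}
{\rm i)} We have $|q|\le p\le2$. The covariant derivatives of $m$ of each
fixed order are $O(1)$. So are the gradient and Hessian of $\log|w|$, for every
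non-zero $w$ in $\Lambda_\R$ or $\wedge^2\Lambda_\R$.

{\rm ii)} Put $d=(|\beta|^2+2-|q|)^{1/2}$ and $d_R(x)=\sup_{B(x,R)}d$. Then
$$\int_Yd^2\lesssim\ve\chi,\qquad\int_Yd_R^{\,6}\lesssim e^R\ve\chi .$$
\end{lemma}

\begin{proof}
From (\ref{structure}) we get $Dp=-Q(Dm,\bar m)=-Q(\beta,\bar m)$ and
$\bar DDm=(Dp)\omega+(2p-2)m$. Hence
\begin{equation}\label{bochner}
\Delta p=|\beta|^2+2p^2-2p-|q|^2 .
\end{equation}
As $|q|\le p$, it follows that $\Delta\log p\ge p-2$ where $p>0$. The
Ahlfors--Schwarz lemma gives $p\le2$. So, after translation by an element of
$O(\Lambda_\R)$, the period map sends $B(x,1)$ into a fixed compact subset of
the period domain. Cauchy's estimates give the rest of i).

By i) we may integrate (\ref{bochner}) over $Y$ without boundary terms:
$$\int_Y(|\beta|^2+p^2-|q|^2)=\int_Yp(2-p)\le2\int_Y(2-p)\le8\pi\ve\chi .$$
Since $2-|q|\le2(2-p)+\frac12(p^2-|q|^2)$, the first estimate in ii) follows.
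The function $d^2$ is bounded and Lipschitz, so
$d_R(x)^6\lesssim\int_{B(x,R+1)}d^2$. Integrating over $x\in Y$ gives the
second.
\end{proof}

Choose the frames so that $q=-|q|$, and write $m=m'+im''$ with $m',m''$ real.
Then $m'\perp m''$ and
\begin{equation}\label{real}
|m'|^2=\tfrac12(p+|q|),\qquad|m''|^2=\tfrac12(p-|q|)\le\tfrac12d^2 .
\end{equation}

\begin{lemma}\label{isotropic}
If $e\in\Lambda_\R$ is non-zero and isotropic, then $|e|=2|\sigma_e|$,
$|\psi_e|\le2|\sigma_e|$ and $\Delta\log|e|\ge\frac12(1-d^2)$. If $e,e'$ span
a totally isotropic plane, then $\Delta\log|e\wedge e'|\ge\frac12(1-d^2)$.
\end{lemma}

\begin{proof}
The $(1,1)$-part of $e$ has length $\sqrt2|\sigma_e|$, and
$\Delta\log|\sigma_e|=p/2$. This proves the first assertion.

For the second, $u=\sigma_{e'}/\sigma_e$ is holomorphic and
$|e\wedge e'|=4|\sigma_e|^2|\im u|$. After a real change of basis we have
$\sigma_e=1$ and $\sigma_{e'}=i$ at the given point. The $(1,1)$-parts of $e$
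and $e'$ are then orthogonal of length $\sqrt2$, so
$|Du|=|Q(e'-ie,m)|\le\sqrt2(|m'|+|m''|)$. By (\ref{real}),
$$\Delta\log|e\wedge e'|=p-\frac{|Du|^2}4\ge\frac{p-\sqrt{p^2-|q|^2}}2
\ge\frac{|q|^2}8\ge\frac{1-d^2}2.\qedhere$$
\end{proof}

The adjoint representation $\mathfrak{sl}_2(\R)$ carries the standard
weight-2 VHS over $\sH$. It satisfies (\ref{structure}) with $p=|q|=2$ and
$\beta=0$. Where $d$ is small, our VHS is close to the sum of this one and a
unitary one.

\begin{lemma}\label{approx}
Let $R\ge1$ and $d_R(x)\le\tau\le1$. Then there is an embedding of polarized
real Hodge structures $\iota:\mathfrak{sl}_2(\R)\to\Lambda_\R$ at $x$, with
image $W_x$, such that the following hold in the Hodge norm at $x$.

{\rm i)} For $y\in B(x,R)$, the vector $\omega(y)$ lies within $\tau e^{O(R)}$
of $W_x\otimes\C$.

{\rm ii)} If $\gamma\in\Gamma$ and $\dist(x,\gamma x)\le R$, then
$\varrho(\gamma)$ lies within $\tau e^{O(R)}$ of an isometry $g_\gamma$ of $Q$
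which acts on $W_x$ by $\pm\iota\,{\rm Ad}(\gamma)\,\iota^{-1}$.
\end{lemma}

\begin{proof}
On $B(x,R)$ we have $|q|\ge1$. The condition $q=-|q|$ defines an isometry
$L\simeq K$, up to sign. Its covariant derivative is $O(d)$, because
$Dq=2Q(\beta,m)$ and $\bar Dq=0$. Use it to identify $L$ with $K$, and put
$n=m'/|m'|$. By (\ref{structure}) and (\ref{real}),
$$\bar D\omega=O(d),\qquad D\omega=\sqrt2\,n+O(d),\qquad
Dn=\sqrt2\,\bar\omega+O(d).$$
The standard VHS satisfies the same equations without error terms. Matching
the frames $\omega,n,\bar\omega$ gives embeddings
$\iota_y:\mathfrak{sl}_2(\R)\to\Lambda_\R$ with images $W_y$, and these are
$\Gamma$-equivariant up to sign.

The flat connection therefore differs by $O(\tau)$ from the direct sum of the
standard connection on $W_y$ and a metric connection on $W_y^\perp$. By
Gronwall's inequality, the two parallel transports along the segment from $x$
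to $y$ differ by at most $\tau e^{O(R)}$. This gives i). Taking $y=\gamma x$
gives ii).
\end{proof}

\section{Short vectors of the lattice}

Let $\lambda=\lambda_1\le\lambda_2\le\cdots$ be the successive minima of
$\Lambda$ for the Hodge norm. They are functions on $Y$. As $\Lambda$ has
covolume $1$, reduction theory gives a basis $e_i$ with
$|e_i|\asymp\lambda_i$ and $\prod|e_i|\asymp1$. In particular
$\lambda\lesssim1$. Since $|Q(v,w)|\le|v||w|$, the lattice vectors of length
less than $1$ span a totally isotropic subspace. Hence $\lambda_3\ge1$.

\begin{proposition}\label{short}
For $0<\eta\le1$ we have $\area\{\lambda\le\eta\}\lesssim(\eta^a+\ve)\chi$.
\end{proposition}

\begin{proof}
For $j=1,2$ define smooth functions on $Y$ by
\begin{equation}\label{bj}
b_j=\Big(\sum_{0\ne w\in\wedge^j\Lambda}|w|^{-400}\Big)^{1/400}.
\end{equation}
The two lattices have rank at most $378$. So, by a packing argument, the
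vectors at least $T$ times as long as the shortest one contribute a fraction
$O(1/T)$ of the sum. Thus $b_1\asymp1/\lambda_1$ and
$b_2\asymp1/(\lambda_1\lambda_2)$. By Lemma \ref{basic}, $\log b_j$ has
bounded gradient and Hessian.

Let $\theta>0$ be small. If $\lambda_1<\min(1,\theta\lambda_2)$, the multiples
of one isotropic vector account for all but a fraction $O(\theta)$ of the
first sum. If $\lambda_2<\theta$, then $e_1,e_2$ span a totally isotropic
plane, and the multiples of $e_1\wedge e_2$ account for all but a fraction
$O(\theta)$ of the second sum. In both cases the remaining terms change
$\Delta\log b_j$ by $O(\theta)$. So Lemma \ref{isotropic} gives an absolute
$\theta$ such that
\begin{align*}
\Delta\log b_1&\le-\tfrac14+d^2&&\text{if }
\lambda_1<\min(1,\theta\lambda_2),\\
\Delta\log b_2&\le-\tfrac14+d^2&&\text{if }\lambda_2<\theta .
\end{align*}

Put $F_1=b_1^{3\kappa}$, $F_2=b_2^{2\kappa}$ and $F=F_1+F_2$, with $\kappa>0$
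a small absolute constant. Under the $j$-th condition we have
$\Delta F_j\le(-\kappa/4+d^2)F_j$, and always $|\Delta F_j|\lesssim F_j$. If
$\lambda_1\ge1$, then $F\lesssim1$. If $\lambda_1\ge\theta\lambda_2$, then
$b_2\gtrsim b_1^2$ and so $F_1\lesssim F^{3/4}$. If $\lambda_2\ge\theta$, then
$b_2\lesssim b_1$ and so $F_2\lesssim F^{2/3}$. Hence on all of $Y$
$$\Delta F\le(-\kappa/8+d^2)F+O(1).$$

For $T\ge1$ the function $\log(F+T)$ has bounded gradient and Laplacian, and
$\Delta\log(F+T)\le\Delta F/(F+T)$. Integrating, we get
$$\int_Y\frac F{F+T}\lesssim(\ve+T^{-1})\chi .$$
Now take $T=\eta^{-3\kappa}$.
\end{proof}

\section{Splitting over $\bar\Q$ along short loops}

Let $W\subset\Lambda_\R$ be a $3$-dimensional subspace of signature $(2,1)$.
Choose a basis $u_1,\dots,u_{25}$ of $W^\perp$ which is orthonormal for $-Q$,
and put
$$\sigma_W=(\sigma_{u_1},\dots,\sigma_{u_{25}}).$$
The family is of Shimura type if and only if $\sigma_W\equiv0$ for some $W$.

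Let $\sW_N$ be the set of those $W$ which are the eigenspace, for an
irrational eigenvalue, of a $Q$-self-adjoint $J\in{\rm End}(\Lambda)$ with all
eigenvalues of absolute value at most $N$.

\begin{proposition}\label{closing}
There is an absolute constant $A_1$ with the following property. Let $H\ge3$,
$R=\log H$ and $\tau\le H^{-A_1}$. Suppose that $d_R(x)\le\tau$, that
$\lambda(x)\ge1/H$, and that $\gamma_1,\gamma_2\in\Gamma$ do not commute and
move $x$ by at most $R$. Then $\gamma_1,\gamma_2$ preserve a $3$-dimensional
subspace $W$ of signature $(2,1)$ with $|\sigma_W|\le H^{O(1)}\tau$ on
$B(x,R)$. Moreover, with $N=H^{O(1)}$, one of the following holds:

{\rm i)} $W^\perp$ is spanned by vectors $v\in\Lambda$ with $-Q(v,v)\le N$;

{\rm ii)} $W\in\sW_N$.
\end{proposition}

\begin{proof}
Call a quantity \emph{moderate} if it is at most $H^{O(1)}$, and \emph{small}
if it is at most $H^{O(1)}\tau$. Call an algebraic integer moderate if all its
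conjugates are. By taking norms, a small moderate algebraic integer of degree
at most $28$ is zero, once $A_1$ is large.

We use a reduced basis of $\Lambda$ at $x$. The coordinate norm and the Hodge
norm then agree up to moderate factors. So the $\varrho(\gamma_i)^{\pm1}$ are
integer matrices with moderate entries.

{\it Step 1: choice of generators.} Two non-commuting elements of a
torsion-free Fuchsian group freely generate the group of a pair of pants or of
a one-holed torus. The trace of their commutator is accordingly $\ge18$ or
$\le-2$ (see \cite{Go}). In particular it differs from $2$ by at least $4$.

Take lifts to $SL_2(\R)$ with $t_i=\tr\gamma_i\ge2$, and put
$t_\pm=\tr\gamma_1\gamma_2^{\pm1}$. Then
$$t_++t_-=t_1t_2,\qquad\tr[\gamma_1,\gamma_2]=t_1^2+t_2^2-t_+t_--2 .$$
So $t_1,t_2,|t_+|,|t_-|$ cannot all lie in $[2,2.1]$. Hence the group has
generators $\gamma,\gamma'$ among $\gamma_1,\gamma_2,\gamma_1\gamma_2^{\pm1}$
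with $|\tr\gamma|>2.1$.

The axis of $\gamma$ passes within $R+O(1)$ of $x$. After conjugation by a
moderate matrix we therefore have $\gamma={\rm diag}(l,1/l)$ with $l>1.3$, and
$\gamma'=(a_{ij})$ with moderate entries. Since
$$4\le|\tr[\gamma,\gamma'\gamma\gamma'^{-1}]-2|
=|a_{11}a_{12}a_{21}a_{22}|\,(l-1/l)^4,$$
the numbers $1/a_{ij}$ are moderate too. So the three points $\infty$,
$\gamma'\infty$ and $\gamma\gamma'\infty$ of $\P^1(\R)$ are at mutual distance
at least $H^{-O(1)}$.

{\it Step 2: the subspace.} Define $g_\gamma$ and $g_{\gamma'}$ as the
corresponding products of the $g_{\gamma_i}^{\pm1}$ of Lemma \ref{approx}. Let
$e^0\in W_x$ be a unit eigenvector of $g_\gamma$ for the eigenvalue $\pm l^2$.
By Step 1, the vectors $e^0$, $g_{\gamma'}e^0$ and $g_\gamma g_{\gamma'}e^0$
span $W_x$, and their exterior product has length at least $H^{-O(1)}$.

The other eigenvalues of $g_\gamma$ have absolute value at most $1$, and
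$g_\gamma$ is conjugate to a normal matrix by a moderate matrix with moderate
inverse. As $\varrho(\gamma)-g_\gamma$ is small, $\varrho(\gamma)$ has a
simple real eigenvalue $\nu$ whose eigenline makes a small angle with $e^0$. A
non-zero column $e$ of the adjugate of $\nu-\varrho(\gamma)$ spans this line.
Its coordinates are moderate elements of $\Z[\nu]$. Put
$$W=\R e+\R\gamma'e+\R\gamma\gamma'e .$$

This space is at small distance from $W_x$. So it has signature $(2,1)$, and
$\sigma_W$ is small on $B(x,R)$ by Lemma \ref{approx}. Let $w$ be the image of
one of the three generators of $W$ under $\gamma$ or $\gamma'$. The
coordinates of $e\wedge\gamma'e\wedge\gamma\gamma'e\wedge w$ are small
moderate algebraic integers, so they vanish. Thus $W$ is invariant.

{\it Step 3: the field of definition.} Let $P$ be the $Q$-orthogonal projector
onto $W$, and $F\subset\Q(\nu)$ the field generated by its entries. Let
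$k\in\Z$ be the norm of the Gram determinant of the three generators of $W$.
Then $k\ne0$ is moderate, and the entries of $kP$ are moderate algebraic
integers. If $F=\Q$, the columns of $k(1-P)$ give i).

Suppose that $F\ne\Q$. A conjugate $P'$ of $P$ is a self-adjoint projector of
rank $3$ commuting with $\gamma$ and $\gamma'$. As $\nu$ is simple, $P'e$ is
$e$ or $0$. Hence $P'=P$ or $P'P=0$. By Galois symmetry, distinct conjugates
of $W$ are orthogonal to each other. A non-zero subspace of $W^\perp\otimes\C$
is not orthogonal to its complex conjugate, so $F$ is totally real.

Some combination $\xi$ of the entries of $kP$, with integer coefficients of
size $O(1)$, generates $F$. Then $J={\rm Tr}_{F/\Q}(\xi kP)$ is integral and
self-adjoint. Its non-zero eigenvalues are the conjugates of $k\xi$, and $W$
is the eigenspace for $k\xi$. This is ii).
\end{proof}

\section{Counting the splittings over $\Q$}

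Fix $N\ge2$ and $0<\eta\le\eta_0$. Put
$$\sV=\{v\in\Lambda:\ -N\le Q(v,v)<0,\ \sigma_v\not\equiv0\},\qquad
\hat Y=\Gamma\backslash(\sH\times\sV).$$
Then $\hat Y$ is a covering of $Y$, in general disconnected, and $|\sigma_v|$
is a function on it.

\begin{proposition}\label{rational}
There is an absolute constant $c_0>0$ with the following property. Suppose
that the subset $\{|\sigma_v|<c_0\eta^2\lambda^2\}$ of $\hat Y$ contains $k$
disjoint finite connected graphs whose fundamental groups have non-abelian
images in $\Gamma$. Then
$$k\le N^{O(1)}(\eta^a+\ve\eta^{-4})\chi .$$
\end{proposition}

The graphs force the sublevel sets of $|\sigma_v|$ to have very negative Euler
number, and we bound this Euler number by a curvature integral. The difficulty
is that near the boundary of the moduli space arbitrarily many $\sigma_v$ can
be small at the same point. We first group these vectors together.

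Fix $x\in\sH$, and consider the $v\in\sV$ with $|\sigma_v|<1/20$. For two of
them, (\ref{norm}) shows that either $v-v'$ is isotropic and $|v-v'|<1/5$, or
$|v-v'|\ge1$. The first alternative is therefore an equivalence relation. We
call its classes \emph{clusters}. Since $|v|^2\le N+1$, each cluster is
finite, and there are at most $N^{O(1)}$ clusters.

For a cluster put $r=\min|\sigma_v|$. We consider only clusters with
$r<1/100$. For a unit vector $u$ in the fibre of $L^{-1}\otimes K$ put
$$G(u)=\min_v\big(\re(\bar u\psi_v)+4|\sigma_v|\big),$$
where $v$ runs through the cluster. Define
$$\psi=\frac1\pi\int_{|u|=1}G(u)\,u\,|du|,\qquad s=(4r^2+|\psi|^2)^{1/2}.$$
The formula for $\psi$ is modelled on the Steiner point of a convex set. If a
single $v$ attains the minimum for all $u$, then $\psi=\psi_v$.

\begin{lemma}\label{cluster}
As $x$ varies, $r$ and $\psi$ are locally Lipschitz, and almost everywhere
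$$|\nabla r|+|\bar D\psi|\lesssim s,\qquad|D\psi|\lesssim s+\sqrt N\,d .$$
Where $r<\lambda/8$, we have locally $r=|\sigma_v|$ and $\psi=\psi_v$ for a
single $v$.
\end{lemma}

\begin{proof}
Let $|\sigma_{v_0}|=r$ at $x$. By Lemma \ref{isotropic}, every $v$ in the
cluster satisfies $|\psi_v-\psi_{v_0}|\le2|\sigma_v-\sigma_{v_0}|$. If $v$
attains the minimum $G(u)$, comparison with $v_0$ gives
$4|\sigma_v|\le4r+2(|\sigma_v|+r)$. So $|\sigma_v|\le3r$ and $|v-v_0|\le8r$.

It follows that $\psi=\psi_{v_0}+O(r)$. It also follows that near $x$ the
minima defining $r$ and $G$ are taken over one fixed finite set of vectors,
which gives the Lipschitz property. For a minimizing $v$, the functions
$\psi_{v-v_0}$ and $|\sigma_v|$ have pointwise Lipschitz constant $O(s)$ at
$x$, by (\ref{ode}). Hence so do $r$, $G(u)-\re(\bar u\psi_{v_0})$ and
$\psi-\psi_{v_0}$. The estimates now follow from (\ref{ode}) for $v_0$.

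If $r<\lambda/8$ and $v\ne v_0$, then $|\sigma_v|\ge\lambda/2-r>3r$. This
proves the last assertion.
\end{proof}

Thus an expression in $r$ and $\psi$ which vanishes for $s\ge\eta$ can be
summed over all clusters. The sum is locally finite and $\Gamma$-invariant.

For $v\in\sV$ put $z_v=\psi_v/\sigma_v=D\log|\sigma_v|^2$, so that
$\bar Dz_v=p$, and
$$s_v=(4|\sigma_v|^2+|\psi_v|^2)^{1/2},\qquad
\mu_v=\frac4{4+|z_v|^2}+\frac{4|Dz_v|^2}{(4+|z_v|^2)^2}.$$

\begin{lemma}\label{mass}
The integral of $\mu_v$ over the subset
$\{|\sigma_v|<\lambda/20,\ s_v\le\eta^2\}$ of $\hat Y$ is at most
$N^{O(1)}(\eta^a+\ve\eta^{-4})\chi$.
\end{lemma}

\begin{proof}
We identify $(1,0)$-forms with real vector fields so that $Du$ corresponds to
$\nabla u$. Then $\dv\alpha=\re\bar D\alpha$. We shall construct a vector
field on $Y$ whose divergence dominates the integrand, up to small errors.

{\it Step 1: a field for each cluster.} Let $\zeta$ be a section of a
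Hermitian line bundle on which $\bar DD-D\bar D$ is multiplication by
$\Theta$. Put
$$\alpha(\zeta)=\frac{\bar\zeta D\zeta-\zeta\,\overline{\bar D\zeta}}
{4+|\zeta|^2}.$$
Differentiating, one finds
\begin{equation}\label{div}
\dv\alpha(\zeta)=\frac{4(|D\zeta|^2-|\bar D\zeta|^2)}{(4+|\zeta|^2)^2}
+\frac{\Theta|\zeta|^2}{4+|\zeta|^2}.
\end{equation}
By smoothing, this holds in the sense of distributions for Lipschitz $\zeta$.

Where $r>0$, put $\zeta=\psi/r$ and
$$\alpha_0=\alpha(\zeta)=
s^{-2}\big(\bar\psi D\psi-\psi\,\overline{\bar D\psi}\big).$$
Lemma \ref{cluster} gives $|\bar D\zeta|\lesssim4+|\zeta|^2$. Hence
$\dv\alpha_0\ge-O(1)$.

Where $r<\lambda/8$, let $v$ be as in Lemma \ref{cluster} and put
$$\alpha_1=\alpha_0+4s^{-2}\bar\sigma_v\psi_v=z_v+\alpha(z_v).$$
Apply (\ref{div}) with $\Theta=-2$. Since $2-d^2\le p\le2$,
$$\dv\alpha_1=p-2+\frac8{4+|z_v|^2}+\frac{4(|Dz_v|^2-p^2)}{(4+|z_v|^2)^2}
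\ge\mu_v-d^2 .$$
At a zero of $\sigma_v$ of order $j$, in a local coordinate $w$, the form
$\alpha_1-(j-1)\,dw/w$ is smooth. So the zero contributes a non-negative point
mass, and the inequality holds across it.

Let $\kappa=\min(1,\max(0,2-20r/\lambda))$ and
$\alpha=\kappa\alpha_1+(1-\kappa)\alpha_0$. We have
$|\nabla\kappa|\lesssim s/r$ and $|\alpha_1-\alpha_0|\lesssim r/s$. Therefore
\begin{equation}\label{divalpha}
\dv\alpha\ge-O(1)\ \text{ everywhere},\qquad
\dv\alpha\ge\mu_v-d^2\ \text{ where }r<\lambda/20 .
\end{equation}
Lemma \ref{cluster} also gives
\begin{equation}\label{sizealpha}
\alpha=D\log s^2+O(1),\qquad|\alpha|+|\nabla\log s|\lesssim1+\sqrt N\,d/s .
\end{equation}

{\it Step 2: cutting off.} By (\ref{ode}),
$Dz_v=-z_v^2+(Q(v,\beta)-q\bar\sigma_v)/\sigma_v$. Using the first term of
$\mu_v$ if $|z_v|^2\le8$, and the second term otherwise, we obtain
\begin{equation}\label{lowermu}
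\mu_v\ge\tfrac13-O(Nd^2/s_v^2).
\end{equation}
Let
$$\phi(s)=\max\big(0,\ \min(1,(\eta^2/s)^a)-\eta^a\big).$$
It vanishes for $s\ge\eta$, and it is a constant $\ge1/2$ for $s\le\eta^2$. In
between, $|s\phi'|=a(\phi+\eta^a)$. By (\ref{sizealpha}),
$$\dv(\phi(s)\alpha)\ge\phi\dv\alpha-O(a)(\phi+\eta^a)(1+Nd^2\eta^{-4}).$$
Take $a$ small. Where $r<\lambda/20$, (\ref{divalpha}) and (\ref{lowermu})
show that the divergence is at least
$\frac12\phi\mu_v-O(\eta^a+Nd^2\eta^{-4})$. Elsewhere it is at least
$-O(1+Nd^2\eta^{-4})$, and there $s\le\eta$ implies $\lambda\le10\eta$.

Let $\Xi$ be the sum of $\phi(s)\alpha$ over all clusters. We have shown that
$\dv\Xi\ge M_+-M_-$ on $Y$, where $M_\pm\ge0$, the integral in the lemma is at
most $4\int_YM_+$, and
$$\int_YM_-\le N^{O(1)}\Big(\eta^a\chi+\eta^{-4}\int_Yd^2
+\area\{\lambda\le10\eta\}\Big).$$
By Lemma \ref{basic} and Proposition \ref{short}, it remains to prove
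$\int_YM_+\le\int_YM_-$.

{\it Step 3: the cusps.} By (\ref{sizealpha}), $\Xi$ differs by a bounded
field from $\nabla\Psi$, where $\Psi\le0$ is the sum over the clusters of
$-\int_s^\infty2\phi(t)\,dt/t$. At each cusp use the standard coordinate
$x+iy$ with $x\in\R/\Z$. Let $\Psi_0(y)$ be the mean of $\Psi$ over $x$.

Let $\theta$ be the test function which at each cusp is $0$ for $y\ge T'$ and
linear in $y$ on $[T,T']$, and which is $1$ on the rest of $Y$. Then
$$\int_Y\theta(M_+-M_-)\le-\int_Y\langle\nabla\theta,\Xi\rangle
=\sum_{\rm cusps}\frac{\Psi_0(T')-\Psi_0(T)}{T'-T}+o(1)$$
as $T'\to\infty$. Since $\Psi_0(T')\le0$, the upper limit of the right side is
at most $0$. Now let $T\to\infty$.
\end{proof}

With $b_1\asymp1/\lambda$ as in (\ref{bj}), define on $\hat Y$
$$h=\log\frac{|\sigma_v|\,b_1^2}{c_1\eta^2}.$$
Where $|\nabla h|\le1$ we have $|z_v|\lesssim1$, and hence
\begin{equation}\label{hess}
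s_v\lesssim|\sigma_v|,\qquad1+|\nabla^2h|^2\lesssim\mu_v .
\end{equation}
We choose the absolute constant $c_1>0$ so small that $|\sigma_v|\le1/2$ on
$\{h\le1\}$, and that $\{h\le1,\ |\nabla h|\le1\}$ lies in the set of Lemma
\ref{mass}. We then choose $c_0$ so that the set in Proposition
\ref{rational} lies in $\{h<0\}$. The map $\{h\le1\}\to Y$ is proper.

\begin{lemma}\label{ends}
Over a sufficiently small punctured disc at a cusp, $\{h\le1\}$ consists of
finitely many copies of that disc. On each copy,
$y\,\partial h/\partial y\to-\infty$ as $y\to\infty$.
\end{lemma}

\begin{proof}
In this proof the constants may depend on all the data. Let $\sN$ be the
logarithm of the local monodromy, $\xi=x+iy$ with $0\le x\le1$, and
$w=e^{2\pi i\xi}$. By the nilpotent orbit theorem \cite{Sch}, $L$ is spanned
by $\tilde\omega=\exp(\xi\sN)\,\omega_0(w)$ with $\omega_0$ holomorphic at
$0$.

Let $M_\bullet$ be the weight filtration of $\sN$, centred at $0$. The space
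$I=M_{-1}$ is totally isotropic and killed by $\sN$. If $\sN^2=0$, it is a
plane and $\sN M_0=0$; put $j=1$. Otherwise it is a line containing
$\sN M_0$; put $j=2$. Fix a rational splitting of $M_\bullet$ and a constant
norm $\|\cdot\|$. The norm estimates (\cite{Sch}, \cite{CKS}) say that for
large $y$
$$|v|^2\asymp\sum_ly^l\|v_l\|^2,\qquad|\tilde\omega|\asymp y^{j/2}.$$
For $e\in I_\R$ we get $|e|\asymp y^{-j/2}\|e\|$. So $b_1\gtrsim y^{j/2}$, and
\begin{equation}\label{oni}
|Q(e,\omega_0(w))|=\tfrac12|e|\,|\tilde\omega|\asymp\|e\| .
\end{equation}

On $\{h\le1\}$ we have $|v|^2\le N+1$. For large $y$ this forces $v=v_0+e$,
with $v_0$ in a fixed finite subset of $M_0\cap\Lambda$ and
$e\in I\cap\Lambda$. Then
$$Q(v,\tilde\omega)=Q(v_0+e-\xi\sN v_0,\ \omega_0(w)).$$
If $\sN v_0\ne0$, then $e$ is a real multiple of $\sN v_0$, and (\ref{oni})
gives $|Q(v,\tilde\omega)|\gtrsim y$. If $\sN v_0=0$, then (\ref{oni}) gives
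$|Q(v,\tilde\omega)|\ge1$ for all but finitely many $e$. Hence
$|Q(v,\tilde\omega)|\gtrsim1$, except for finitely many $v$ satisfying
$\sN v=0$ and $Q(v,\omega_0(0))=0$.

For the non-exceptional $v$ we get $|\sigma_v|b_1^2\gtrsim y^{j/2}$, so $h>1$
for large $y$. For an exceptional $v$, the function $Q(v,\omega_0(w))$
vanishes to a finite order $n\ge1$. The gradient of $\log|\tilde\omega|$ is
bounded, by (\ref{oni}) and Lemma \ref{basic}. Therefore
$y\,\partial h/\partial y=-2\pi ny+O(1)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{rational}]
Let $t\in(0,1)$ be a regular value of $h$. By Lemma \ref{ends}, $\{h\le t\}$
is a compact bordered surface with finitely many punctures, and $\sigma_v$ has
finitely many zeros on it.

Suppose that a component $\Omega$ contains $k'\ge1$ of the graphs. Take
disjoint regular neighbourhoods of them and fill in the complementary discs.
No such disc contains one of the graphs. We obtain $k'$ disjoint subsurfaces
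with non-abelian fundamental group, whose complement has no disc component. So
the Euler number satisfies $\eu(\Omega)\le-k'$.

Remove from $\Omega$ small discs around the punctures and the zeros of
$\sigma_v$. This gives a compact surface $\Omega'$ with
$\eu(\Omega')\le-k'$. The field $\nabla h$ is transverse to
$\partial\Omega'$, and $|\nabla h|>1$ on the new boundary circles.

Let $\vartheta$ be the connection form of the unit field
$\nabla h/|\nabla h|$. Its exterior derivative is the area form, and
$|\vartheta|\le|\nabla^2h|/|\nabla h|$. By transversality and Gauss--Bonnet,
$2\pi\eu(\Omega')=\int_{\partial\Omega'}\vartheta-\area(\Omega')$. Let $T$ be
a fixed smooth function of $|\nabla h|$, equal to $0$ for $|\nabla h|\le1/2$
and to $1$ for $|\nabla h|\ge1$. Stokes' theorem for $T\vartheta$ gives
$$2\pi\eu(\Omega')=\int_{\Omega'}dT\wedge\vartheta-\int_{\Omega'}(1-T)
+\int_{\partial\Omega'}(1-T)\vartheta .$$
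Summing over the components that contain graphs, we get
$$k\lesssim\int_{h\le1,\ |\nabla h|\le1}(1+|\nabla^2h|^2)
+\int_{h=t,\ |\nabla h|\le1}\frac{|\nabla^2h|}{|\nabla h|}.$$
Integrate over $t\in(0,1)$. By the coarea formula, the second term is then
bounded by the first. Now apply (\ref{hess}) and Lemma \ref{mass}.
\end{proof}

\section{Counting the splittings over totally real fields}

The subspaces in $\sW_N$ correspond to compact Shimura curves, so this case is
simpler.

\begin{lemma}\label{few}
Let $N\ge2$. At any $x\in\sH$ there are at most $N^{O(1)}$ subspaces
$W\in\sW_N$ with $\min_{B(x,1)}|\sigma_W|\le1$. If there is one, then
$\lambda(x)\ge N^{-O(1)}$.
\end{lemma}

\begin{proof}
Let $J$ define $W$. Choose the orthonormal basis $u_i$ of $W^\perp$ to consist
of eigenvectors of $J$. By (\ref{norm}) and Lemma \ref{basic}, $|u_i|\lesssim1$
at $x$. Hence $J$ has norm $O(N)$ at $x$.

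Suppose that $e\in\Lambda$ is shorter than a sufficiently large negative power
of $N$. Then the integers $Q(J^ie,e)$ vanish for $0\le i\le27$. So every
eigencomponent of $e$ is isotropic. As $W^\perp$ is definite, $e$ lies in $W$.
But the eigenvalue of $J$ on $W$ is irrational, so $e=0$.

Thus $\lambda(x)\ge N^{-O(1)}$. In a reduced basis the entries of $J$ are then
integers of size $N^{O(1)}$, which gives the count.
\end{proof}

\begin{proposition}\label{irrational}
Suppose that $f$ is not of Shimura type. Let $N\ge2$ and $0<\eta\le\eta_0$.
The set of $x\in Y$ such that $|\sigma_W|\le\eta$ on $B(x,1)$ for some
$W\in\sW_N$ has area at most $N^{O(1)}(\eta^a+\ve^{1/3}\eta^{-2})\chi$.
\end{proposition}

\begin{proof}
Fix $W$ and put $\ell=\log|\sigma_W|$. Since $\sigma_W$ is holomorphic and not
identically zero, $\Delta\ell\ge p/2$. Let $u=u_W$ be the convolution of
$\ell$ with a fixed smooth radial probability kernel supported in the unit
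ball. Convolution commutes with $\Delta$, so $\Delta u\ge1-d_3^2$. We claim
that
\begin{equation}\label{grad}
|\nabla u|\lesssim1+d_3e^{-u}.
\end{equation}

Put $\ell_j=\max_{B(x,j)}\ell$. The sub-mean value inequality on the ball of
radius $2$ about a point where $\ell_1$ is attained gives
$\int_{B(x,1)}(\ell_3-\ell)\lesssim\ell_3-\ell_1$. Hence
$|\nabla u(x)|\lesssim\ell_3-\ell_1$. In (\ref{ode}) we have
$|Q(u_i,\beta)|\le(1+2|\sigma_{u_i}|)d$. So Gronwall's inequality and Cauchy's
estimate give
$$e^{\ell_3}\lesssim|\sigma_W(x)|+|D\sigma_W(x)|+d_3(x)
\lesssim e^{\ell_1}+d_3(x).$$
As $u(x)\le\ell_1$, this proves (\ref{grad}).

Define $\Phi$ by $\Phi(u)=0$ for $u\ge0$ and
$\Phi'(u)=\min(1,\eta^ae^{-au})-\eta^a$ for $u\le0$. Then
$\Phi''=-a(\Phi'+\eta^a)$ on $(\log\eta,0)$, and $\Phi''=0$ elsewhere. For
small $a$, (\ref{grad}) gives
$$\Delta\Phi(u)\ge\tfrac12\Phi'(u)-O(\eta^a+d_3^2\eta^{-2}).$$

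By Lemma \ref{few}, the $\Gamma$-invariant sum $\sum_W\Phi(u_W)$ is locally
finite and has at most $N^{O(1)}$ non-zero terms at each point. Its support in
$Y$ is compact, because $\lambda\to0$ at the cusps. So its Laplacian has
integral zero, and
$$\int_Y\sum_W\Phi'(u_W)\le N^{O(1)}\Big(\eta^a\chi+\eta^{-2}\int_Yd_3^2\Big).$$
On the set in the proposition the integrand is at least $1/2$. Finally,
$\int_Yd_3^2\lesssim\ve^{1/3}\chi$ by Lemma \ref{basic} and H\"older's
inequality.
\end{proof}

\section{Short loops on the base}

This section concerns only the hyperbolic surface $Y$. Note that
$\#S\le3\chi$.

\begin{lemma}\label{cusps}
If $S\ne\emptyset$, then $\area(Y_R)\ge\#S/4$ for some
$R=4\log(\chi/\#S)+O(1)$.
\end{lemma}

\begin{proof}
Say that a horoball at a parabolic fixed point has size $b$ if its quotient by
its stabilizer has area $b$. The horoballs of size $1$ are disjoint.

Take $b=4\pi\chi/\#S$. Consider the cusps whose horoballs of size $b$ meet no
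other horoball of size $b$. They have disjoint neighbourhoods of area $b$, so
there are at most $\#S/2$ of them.

At each remaining cusp, a horoball of size $1$ lies within $2\log b$ of
another one. Each point of the annulus between the horocycles of sizes $1/2$
and $1$ then has a lift which the two parabolic generators move by at most
$4\log b+O(1)$. These generators do not commute, and the annulus has area
$1/2$.
\end{proof}

\begin{lemma}\label{gonality}
We have $\area(Y_{2R})\gtrsim\chi$ for some $R=2\log\gon(C)+O(1)$.
\end{lemma}

\begin{proof}
We use the following theorem of \cite{GNY}. Let $\nu$ be a finite non-atomic
Borel measure on the round sphere $\P^1$, and let $k\ge1$. Then there are $k$
annuli $\{r_j\le\dist(\cdot,x_j)<r_j'\}$, each of measure
$\gtrsim\nu(\P^1)/k$, whose doubles $\{r_j/2\le\dist(\cdot,x_j)<2r_j'\}$ are
disjoint.

Let $n=\gon(C)$. Apply the theorem to the image of the area measure under a
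map $C\to\P^1$ of degree $n$. For each annulus take the radial piecewise
linear function which is $1$ on it and $0$ outside its double. Its Dirichlet
integral is $O(1)$. Pulling back, we get disjoint sets $E_j\subset Y$ of area
$\gtrsim\chi/k$, and functions $0\le u_j\le1$ with $u_j=1$ on $E_j$ and
$\|\nabla u_j\|_2^2\lesssim n$. At least half of them satisfy
$\|u_j\|_2^2\le4\pi\chi/k$, and we keep only these.

Let $R\ge1$, and take $k=\lfloor\chi/(A_2nR^2)\rfloor$ with $A_2$ a large
absolute constant. If $k=0$, use instead the single function $u_1=1$ and
$E_1=Y$. In both cases
$$\sum_j\area(E_j)\gtrsim\chi,\qquad\|u_j\|_2^2\lesssim nR^2,\qquad
8R^2\|\nabla u_j\|_2^2\le\area(E_j).$$

Let $\tilde u_j(x)$ be the mean of $u_j$ over $B(x,R)$. The geodesic flow
preserves the Liouville measure, so $\|\tilde u_j-u_j\|_2\le R\|\nabla u_j\|_2$.
Hence $\tilde u_j\ge1/2$ on at least half of $E_j$. By the collar lemma, for
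small $r_0$ the set where the injectivity radius is less than $r_0$ has area
$O(r_0\chi)$. So for a small absolute $r_0$ there is a set of area
$\gtrsim\chi$ on which the injectivity radius is at least $r_0$ and some
$\tilde u_j$ is at least $1/2$.

Let $x$ lie in this set, and put $B=B(x,R)$. By Cauchy--Schwarz,
$$\tfrac14\area(B)^2\le\|u_j\|_2^2\sum_{\gamma\in\Gamma}\area(B\cap\gamma B).$$
Suppose that $x\notin Y_{2R}$. Then all the $\gamma$ which contribute lie in
one cyclic group $\langle\gamma_0\rangle$. Put
$\delta_i=\frac12\dist(x,\gamma_0^ix)$. Then $\sinh\delta_i\ge|i|\sinh r_0$.
The set $B\cap\gamma_0^iB$ lies in a ball about the midpoint of $x$ and
$\gamma_0^ix$, whose radius $R'$ satisfies
$\cosh R'\cosh\delta_i\le\cosh R$. So it has area $\lesssim e^R/(1+|i|)$, and
it is empty unless $|i|\lesssim e^R$.

We obtain $e^{2R}\lesssim nR^3e^R$. This is false when $R-2\log n$ is a large
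absolute constant. For such $R$ our set lies in $Y_{2R}$.
\end{proof}

\section{Proof of theorems and corollary}

\begin{lemma}\label{shimura}
If $f$ is of Shimura type, then its period map factors through
$Y\to\Gamma'\backslash\sH$ with $\Gamma'$ an arithmetic Fuchsian group. If
moreover $S\ne\emptyset$, then the subspace spanned by the periods is
rational, and a) and b) of Theorem \ref{main} hold.
\end{lemma}

\begin{proof}
This is essentially the Galois argument of \cite{STZ} and \cite{VZ1}. Let $W$
be the real $3$-dimensional space in the definition. It has signature $(2,1)$,
and it is invariant because the periods span $W_\C$. The monodromy on
$W^\perp$ is unitary. The Higgs field links the three Hodge lines of $W_\C$,
so $W_\C$ is irreducible by Deligne's semisimplicity theorem \cite{De}. It is
not unitary, since its invariant Hermitian form is indefinite.

Let $P$ be the projector onto $W$, and $P'$ its conjugate under an
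automorphism of $\C$. Then $P'$ commutes with the monodromy, so it acts on
$W_\C$ by $0$ or by $1$. Thus distinct conjugates of $W$ are orthogonal, and
there are finitely many. As in Proposition \ref{closing}, $W$ is defined over
a totally real field, and its other conjugates are definite. So the stabilizer
in $O(\Lambda)$ of the disc $\sH\subset\P(W_\C)$ containing the periods acts
on it through an arithmetic Fuchsian group $\Gamma'$.

Let $\sN\ne0$ be the logarithm of a local monodromy. It is rational and
vanishes on $W^\perp$. Hence $\sN=\sN P=\sN P'=\sN PP'$, which forces $P'=P$.
So $W$ is rational, and it is the transcendental space of a very general
fibre. That fibre has Picard number $19$. The image of $\sN^2$ is a rational
isotropic line in $W$, so a conjugate of $\Gamma'$ is commensurable with
$PSL_2(\Z)$.

By \cite{Mo}, a $K3$ surface of Picard number $19$ has a Shioda--Inose
structure, and the abelian surface has the same transcendental lattice. By
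Witt cancellation in $U^3\otimes\Q$, the rational N\'eron--Severi space of the
abelian surface is $W_\Q(-1)$. This is isotropic of rank $3$, so the surface
is isogenous to the square of an elliptic curve. This proves a).

The $(1,1)$-part of $W_\C$ extends to a self-dual line bundle on $C$. So $m$
is a holomorphic section of a line bundle of degree
$\chi-\deg f_*\omega_{X/C}$. It does not vanish on $S$, because $\sN^2\ne0$.
If the degree is zero, then $p\equiv2$. The period map $\sH\to\sH$ is then an
isometry, and it identifies $\Gamma$ with a subgroup of finite index in
$\Gamma'$. This proves b).
\end{proof}

{\bf Proof of Theorem \ref{loops}}:\quad
Let $f$ not be of Shimura type. We show that there are absolute constants
$b,c>0$ such that
\begin{equation}\label{goal}
\area(Y_R)\lesssim\ve^c\chi\qquad\text{for }R=b\log(1/\ve),
\end{equation}
whenever $0<\ve<1$ and $\ve\ge\ve(f)$. If $\ve(f)$ were $0$, letting
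$\ve\to0$ would contradict $Y=\bigcup_RY_R$. So (\ref{goal}) implies the
theorem. Put
$$H=\ve^{-b},\qquad\tau=\ve^{1/12},\qquad\eta=\ve^{1/30}.$$
We take $b$ small compared with $a$ and with the inverses of all the exponents
$O(1)$ below. We may then assume that $\ve$ is smaller than any given absolute
constant.

By Lemma \ref{basic} and Proposition \ref{short}, the set where $d_R>\tau$ or
$\lambda<1/H$ has area $\lesssim(H\ve^{1/2}+H^{-a})\chi$. At every other point
$x$ of $Y_R$, Proposition \ref{closing} gives a subspace $W$ with
$|\sigma_W|\le H^{O(1)}\tau\le\eta$ on $B(x,R)$. By Proposition
\ref{irrational}, the points in case ii) lie in a set of area at most
$H^{O(1)}(\eta^a+\ve^{4/15})\chi$.

Among the points in case i), choose a maximal set with mutual distances
greater than $2R$. If it has $k$ elements, then the points in case i) lie in a
set of area $\lesssim kH^2$.

Let $x$ be one of the chosen points. Since $\sigma_W\not\equiv0$, there is a
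vector $v\in\sV\cap W^\perp$. Its orbit under
$\langle\gamma_1,\gamma_2\rangle$ is finite, because $W^\perp$ is invariant
and definite. For every $v'$ in this orbit we have on $B(x,R)$
$$|\sigma_{v'}|\le\sqrt N\,|\sigma_W|\le H^{O(1)}\tau<c_0\eta^2\lambda^2,$$
since $\lambda\ge H^{-O(1)}$ there by Lemma \ref{basic}.

Thus a finite connected cover of the bouquet of the two geodesic loops at $x$
lifts to the set in Proposition \ref{rational}. Its image is a finite
connected graph. The image in $\Gamma$ of the fundamental group of this graph
contains a subgroup of finite index in the free group
$\langle\gamma_1,\gamma_2\rangle$, so it is non-abelian. The $k$ graphs are
disjoint, because their images in $Y$ are. Proposition \ref{rational} gives
$$k\le H^{O(1)}(\eta^a+\ve^{13/15})\chi .$$
For small $b$, the three area estimates add up to (\ref{goal}).\qed\\

{\bf Proof of Theorem \ref{main}}:\quad
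Put $t=t(C,S)\le3$, and suppose that $f$ is not of Shimura type. By Lemmas
\ref{cusps} and \ref{gonality}, we have $\area(Y_R)\gtrsim t\chi$ for some
$R=4\log(1/t)+O(1)$.

Let $c$ be as in Theorem \ref{loops}. If $R\le c\log(1/\ve(f))$, that theorem
gives $\ve(f)^c\gtrsim t$. Otherwise $\ve(f)^c>e^{-R}\gtrsim t^4$. In both
cases $\ve(f)\gtrsim t^{4/c}$. This is the first assertion, and the rest is
Lemma \ref{shimura}.\qed\\

{\bf Proof of Corollary \ref{cor}}:\quad
For $C=\P^1$ we have $t(C,S)\ge1$ and $S\ne\emptyset$. So i) follows from
Theorem \ref{main}.

For ii), consider the VHS $H^1(E_1)\otimes H^1(E_2)$. Its lattice is $U^2$,
and its local monodromy is unipotent and non-trivial at each point of $S$. Its
Hodge line bundle has degree $(\deg\Delta_1+\deg\Delta_2)/12$. After adding
the constant lattice $E_8(-1)^3$, it satisfies the assumptions of Section 1.

If the inequality in ii) failed, this VHS would be of Shimura type. By Lemma
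\ref{shimura}, its periods would span a rational $3$-dimensional subspace of
$U^2\otimes\C$. The orthogonal line would give a class of type $(1,1)$ in
$H^1(E_1)\otimes H^1(E_2)$, invariant up to sign. Such a class defines an
isogeny over a finite extension, contrary to the assumption.\qed

\end{document}
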